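\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Nm}{\operatorname{Nm}}

\title{Upper bounds on number fields from ramification and the determinant method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are $O_n(X^{c\log n})$ number fields of degree $n$ and absolute discriminant at most $X$. For large $n$, any $c>1/(\sqrt2\log 2)\approx 1.02$ is admissible.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Write $D_K$ for the absolute value of the discriminant of a number field $K$, and $N_n(X)$ for the number of fields of degree $n$ with $D_K\le X$. It is conjectured that $N_n(X)\ll_n X$. Schmidt \cite{Schmidt} proved such a bound with exponent $(n+2)/4$. For large $n$, the exponent was lowered to $\exp(O(\sqrt{\log n}))$ by Ellenberg and Venkatesh \cite{EV}, to $O((\log n)^3)$ by Couveignes \cite{Couveignes}, and to $1.564(\log n)^2$ by Lemke Oliver and Thorne \cite{LOT}.

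We prove that an exponent only slightly larger than $\log n$ suffices.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $n\ge3$,
\[
N_n(X)\ll_n X^{\frac{1}{\sqrt2}\log_2 n+C(\log n)^{2/3}(\log\log n)^{1/3}}.
\]
In particular, if $c>1/(\sqrt2\log 2)=1.0201\ldots$, then $N_n(X)\ll_n X^{c\log n}$ for all large $n$.
\end{theorem}

Like the authors above, we count small points that generate the fields. They use the discriminant to bound the size of these points. We use it a second time, as a source of divisibility: conjugate points collide modulo the ramified primes, so suitable symmetric functions of them are divisible by a high power of $D_K$. Section \ref{sec:setup} explains how this enters the count.

Along the way we obtain a bound that makes no use of ramification. It is asymptotically weaker, but its exponent is explicit in every degree.

\begin{theorem}\label{thm:explicit}
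Let $n,k\ge2$ and $r\ge1$ be integers with $k^r\ge n$. For every $\epsilon>0$,
\[
N_n(X)\ll_{n,k,r,\epsilon}X^{\frac k2\left(r+1+\frac12+\dots+\frac1r\right)+\epsilon}.
\]
\end{theorem}

For large $n$ the best choice here is $k=3$, which gives the exponent $(1.365\ldots+o(1))\log n$. The choice $k=2$ gives $7.29$ for $n\le32$ and $9.6$ for $n\le128$. For every $n\ge28$, it improves on the bounds quoted above and on the refinements of Schmidt's bound in \cite{AGH,BSW}. The conjecture is known for $n\le5$ \cite{DH,CDO,B4,B5}. We do not prove it in any new degree, nor do we obtain an exponent independent of $n$; see Section \ref{sec:scope}. The implied constants in both theorems are ineffective, because we use the Brauer--Siegel theorem.

\section{Setup for the proof}\label{sec:setup}

Let $H$ denote the absolute multiplicative Weil height, with $H(x)=H(1:x)$ for affine points. If $x\in\overline{\Q}^r$ has degree $n$, we write $\x\in(\A^r)^n$ for the tuple of its conjugates. Let $\chi\colon(\A^r)^n\to\A^M$ list the coefficients of
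\[
\prod_{i=1}^n(u_0+u_1x_{i,1}+\dots+u_rx_{i,r}).
\]
These generate the $\Q$-algebra of polynomials symmetric in the $n$ points \cite[Chapter II, \S3]{Weyl}. Thus the image of $\chi$ is the quotient $(\A^r)^n/S_n$, a closed subvariety of dimension $rn$. The point $\chi(\x)$ is rational, has height $O(H(x)^n)$, and determines $x$ up to conjugacy.

We first describe the argument informally. Each field with $D_K\asymp X$ is generated by a point $x$ in general position with $H(x)\approx X^{1/2n}$. Consider the symmetric polynomials of degree at most $d$ in each of the $n$ points, with $d$ large. Their values at $\x$ form a rational point of height about $X^{d/2}$. They span a space of dimension about $(d^r/r!)^n/n!$, and when $n\approx k^r$ this is roughly the number of monomials of degree at most $nd/k$ in $rn$ variables. The determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB} therefore suggests that $\chi(\x)$ is nearly determined by its class modulo $Q$ once $Q^{nd/k}>X^{d/2}$. There are $Q^{rn}\approx X^{kr/2}$ classes, which accounts for the main term in Theorem \ref{thm:explicit}. Even if $k$ could be any real number, this would give no constant below $\exp(1)/2\approx1.36$.

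Now restrict to polynomials that vanish to order $m$ whenever two of the points coincide. Their values share the factor $D_K^{m/2}$, so the height falls to $X^{(d-m)/2}$, and the predicted exponent becomes
\begin{equation}\label{eq:heuristic}
\frac{kr}{2}\Big(1-\frac md\Big).
\end{equation}
For $k=2$, we will see that enough polynomials survive when $1-m/d\approx1/\sqrt2$.

The obstacle is that the determinant method produces only an auxiliary hypersurface. We must continue on subvarieties about which we know almost nothing, and we cannot afford a new modulus of size $Q$ in each dimension. We deal with this by measuring a space of polynomials in a way that cannot decrease on passing to a general subvariety.

Varieties will be closed in affine space and defined over $\overline{\Q}\subset\C$. Fix $s\ge1$ and put $q=s/(s+1)$. Let $Z\subset\A^M$ be irreducible of dimension $e$, and let $\Lambda$ be a finite-dimensional $\Q$-space of polynomials. For a smooth complex point $y\in Z$, let $\rho_j(y)$ be the rank of $\Lambda\otimes\C\to\mathcal O_{Z,y}/\mathfrak m_y^{j+1}$. Its maximum $\rho_j(\Lambda,Z)$ is attained on a dense open set. Define
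\[
\mu(\Lambda,Z):=(1-q)^{e+1}\sum_{j\ge0}\rho_j(\Lambda,Z)\,q^j.
\]
Since $\rho_j\le\binom{j+e}{e}$, we have $0\le\mu\le1$. If $Z$ is a point, then $\mu$ is $0$ or $1$ according as $\Lambda$ vanishes there or not. Our main tool is the following.

\begin{proposition}\label{prop:cover}
Let $Y\subset\A^M$ be irreducible of dimension $N\ge1$, and let $\Lambda$ be spanned by polynomials $f_1,\dots,f_R$ with integer coefficients. Suppose that $\mu(\Lambda,Y)\ge\gamma>0$. Let $0<\delta<1$, and put
\[
e_0:=24\delta^{-2}\log(2N^3/\gamma),\qquad \kappa:=\frac{1+1/N}{(1-\delta)s}.
\]
There is a dense open $U\subset Y$, on which the $f_i$ have no common zero, with the following property. For $B\ge1$, the rational points $y\in U$ with
\[
H(y)\le B\quad\text{and}\quad H(f_1(y):\dots:f_R(y))\le B
\]
lie on $O(B^\kappa)$ varieties of dimension less than $e_0$ and degree $O(1)$. The implied constants are independent of $B$.
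\end{proposition}

Besides B\'ezout's theorem, we use two standard facts about an irreducible $Z\subset\A^M$ of dimension $e$.
\begin{itemize}
\item[(V1)] There are $M-e$ polynomials of degree at most $\deg Z$, vanishing on $Z$, with a maximal Jacobian minor $J$ that is not identically zero on $Z$. (Take $e$ coordinates forming a transcendence basis, and the minimal equations of the others over them.) Where $J\ne0$, the variety is smooth and the $e$ variables not used in the minor are local coordinates.
\item[(V2)] The $p$-integral rational points of $Z$ occupy at most $(\deg Z)p^e$ classes modulo $p$. Indeed, reduction at a place above $p$ increases neither dimension nor degree.
\end{itemize}

\section{Covering rational points by subvarieties}

We need two properties of $\mu$. The first comes from differentiating with respect to a general base point, an idea familiar from work of Ein, K\"uchle, and Lazarsfeld \cite{EKL} on Seshadri constants.

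\begin{lemma}\label{lem:monotone}
Let $Z\subset\A^M$ be irreducible. There is a hypersurface not containing $Z$ such that $\mu(\Lambda,Z')\ge\mu(\Lambda,Z)$ for every irreducible $Z'\subset Z$ not contained in that hypersurface. Its degree is bounded in terms of $M$, $\deg Z$, and the degrees of the polynomials in $\Lambda$.
\end{lemma}

\begin{proof}
Call a smooth point $y\in Z$ \emph{general} if $\rho_j(y)$ is maximal for every $j$. Such points exist, as we exclude only countably many proper closed subsets. Take holomorphic coordinates $z_1,\dots,z_e$ centered at a general point $y$. Let $W_j$ consist of the degree $j$ Taylor terms of those $f\in\Lambda\otimes\C$ that vanish on $Z$ to order at least $j$ at $y$. Put $W=\bigoplus W_j$ and $W(q)=\sum_j(\dim W_j)q^j$, so that $\mu(\Lambda,Z)=(1-q)^eW(q)$.

We claim that $W$ is closed under differentiation. Let $j\ge1$. Since $\rho_{j-1}$ is constant near $y$, any $f$ as above extends to a holomorphic family $f_w\in\Lambda\otimes\C$ with
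\[
f_w(z)=\sum_{|a|\ge j}c_a(w)(z-w)^a.
\]
At $w=0$, the derivative $\partial f_w/\partial w_i$ lies in $\Lambda\otimes\C$ and vanishes to order at least $j-1$. Its term of degree $j-1$ is $-\partial/\partial z_i$ of the degree $j$ term of $f$. This proves the claim.

It follows that $W_j=0$ for $j\ge\dim\Lambda$. Hence a smooth point is general as soon as $\rho_j$ is maximal there for $j\le\dim\Lambda$. In the coordinates of (V1), the relevant Taylor coefficients are polynomials of bounded degree divided by bounded powers of $J$. Multiplying $J$ by the numerators of suitable minors, we obtain a hypersurface of bounded degree off which every point of $Z$ is general.

If $Z'$ is not contained in this hypersurface, we may choose $y$ to be also a smooth point of $Z'$, and coordinates in which $Z'$ is given by $z_{e'+1}=\dots=z_e=0$. The restriction $W'=W|_{z_e=0}$ is again closed under differentiation. The map $g\mapsto(\partial^ig/\partial z_e^i)|_{z_e=0}$ embeds
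\[
(W\cap z_e^i\C[z])/(W\cap z_e^{i+1}\C[z])
\]
in $W'$ and lowers degrees by $i$. Therefore $W(q)\le W'(q)/(1-q)$. After $e-e'$ such steps we reach a space $W''$ consisting of initial Taylor terms of $\Lambda\otimes\C$ on $Z'$, and so
\[
\mu(\Lambda,Z)\le(1-q)^{e'}W''(q)\le\mu(\Lambda,Z').\qedhere
\]
\end{proof}

The second property says that $\mu$ barely changes when we impose too few linear conditions for the determinant method to be effective. List the elements $a_1,a_2,\dots$ of $\Z_{\ge0}^e$ in order of total degree, and put $\nu_e(h)=|a_1|+\dots+|a_h|$.

\begin{lemma}\label{lem:loss}
Let $0<\delta<1$, and let $Z$ be irreducible of dimension $e\ge4/\delta$. If $\Lambda'\subset\Lambda$ has codimension $h\ge1$ and $\nu_e(h)<(1-\delta)seh$, then
\[
\mu(\Lambda',Z)\ge\mu(\Lambda,Z)-\exp(-\delta^2e/24).
\]
\end{lemma}

\begin{proof}
Put $b=|a_h|$. If $b\ge1$, the vectors of degree less than $b$ have mean degree $(b-1)e/(e+1)$, and this is at most $\nu_e(h)/h$. In all cases, then,
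\[
b\le1+(1-\delta)s(e+1)\le(1-\delta/2)se.
\]
Passing to $\Lambda'$ lowers $\rho_j$ by at most $\min\{h,\binom{j+e}{e}\}$, which is the number of $i\le h$ with $|a_i|\le j$. So $\mu$ falls by at most
\[
(1-q)^e\sum_{i\le h}q^{|a_i|}\le\operatorname{Prob}\big(\xi_1+\dots+\xi_e\le(1-\delta/2)se\big),
\]
where the $\xi_i$ are independent and equal $j\ge0$ with probability $(1-q)q^j$. They have mean $s$ and second moment $2s^2+s\le3s^2$, so $\mathbb E\exp(-\lambda\xi_i)\le\exp(-\lambda s+\frac32\lambda^2s^2)$ for $\lambda\ge0$. Markov's inequality with $\lambda=\delta/(6s)$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $U$ be the complement in $Y$ of the hypersurface from Lemma \ref{lem:monotone}. Taking $Z'$ to be a point shows that the $f_i$ have no common zero on $U$. Let $\mathcal S$ be the set of points to be covered; we may assume that $B$ is large. Put
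\[
s'=(1-\delta)s,\qquad L=N^3,\qquad P=(2RB)^{1/(s'L)},\qquad\gamma_\ell=\gamma\,\frac{L+\ell}{2L}.
\]

For $y\in\mathcal S$, choose $\lambda_y\in\Q^\times$ so that $\lambda_y(f_1(y),\dots,f_R(y))$ is a primitive integer vector. Given a subspace $\Lambda'\subset\Lambda$, call $\Sigma\subset\mathcal S$ \emph{$\Lambda'$-independent} if evaluation $\Lambda'\to\Q^\Sigma$ is surjective. The primitive vectors attached to such a $\Sigma$ form a matrix of rank $|\Sigma|$. Let $g(\Sigma)$ be the greatest common divisor of its maximal minors, with $g(\emptyset)=1$. Let $g_\ell(\Sigma)$ be the part of $g(\Sigma)$ composed of primes at most $2^{\ell+1}P$. By Laplace expansion,
\begin{equation}\label{eq:laplace}
g_\ell(\Sigma)g_\ell(\Sigma')\mid g_\ell(\Sigma\sqcup\Sigma')
\end{equation}
whenever the disjoint union is independent.

\medskip
\noindent\emph{Claim.} Let $-N<\ell\le L$ be an integer, $Z\subset Y$ an irreducible variety of dimension $e$, $\Lambda'\subset\Lambda$ a subspace, and $\mathcal T\subset\mathcal S\cap Z$. Suppose that
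\begin{itemize}
\item[(a)] $\mu(\Lambda',Z')\ge\gamma_\ell$ for every irreducible $Z'\subset Z$ meeting $\mathcal T$;
\item[(b)] $g_\ell(\Sigma)<P^{s'\ell|\Sigma|}$ for every nonempty $\Lambda'$-independent $\Sigma\subset\mathcal T$.
\end{itemize}
Then $\mathcal T$ is covered by $O(P^{\ell+Ne})$ varieties of dimension less than $e_0$ and degree $O(1)$. Here the constants may also depend on a bound for $\deg Z$.
\medskip

The hypotheses hold for $(\ell,Z,\Lambda',\mathcal T)=(L,Y,\Lambda,\mathcal S)$, by the choice of $U$ and because $g(\Sigma)\le(RB)^{|\Sigma|}$. Since $P^{L+N^2}\ll B^\kappa$, the claim implies the proposition. We prove it by induction on $e$ and, for fixed $e$, on $\ell$.

By (a), each single point of $\mathcal T$ is $\Lambda'$-independent. If $\ell\le0$, then (b) forces $\mathcal T$ to be empty. If $\ell\ge1$ and $e<e_0$, then $Z$ itself is a cover. So assume that $\ell\ge1$, $e\ge e_0$, and $\mathcal T\neq\emptyset$. Note that $e_0\ge4/\delta$.

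Call a subset of $\mathcal T$ \emph{degenerate} if it lies on a hypersurface of degree $O(1)$ not containing $Z$. Conditions (a) and (b) pass to subvarieties and subsets. By B\'ezout's theorem and induction on $e$, a degenerate set therefore has a cover of size $O(P^{\ell+Ne-N})$.

We next divide $\mathcal T$ into residue classes. We may assume that every polynomial of degree at most $\deg Z$ vanishing on $\mathcal T$ vanishes on $Z$, since otherwise $\mathcal T$ is degenerate. By Cramer's rule, the space of these polynomials has a basis with integer coefficients of size $B^{O(1)}$. Choose the equations in (V1) from this basis, and discard the degenerate set on which $J=0$. For each remaining $y$, the numbers $J(y)$ and $\lambda_y$ and the coordinates of $y$ have height $P^{O(1)}$. Hence, among the first $O(1)$ primes in $(2^\ell P,2^{\ell+1}P]$, there is a $p$ at which $y$ is integral and $J(y)$ and $\lambda_y$ are units. Sort the points by such a $p$ and by their reduction modulo $p$. By (V2), this gives $O(P^e)$ classes.

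Fix a class $\mathcal T'$. By Hensel's lemma, the $f_i$ are given on $\mathcal T'$ by power series over $\Z_p$ in $e$ parameters lying in $p\Z_p$. When an $h\times h$ minor is expanded in these parameters, only terms with $h$ distinct monomials survive. Thus, as in \cite{HB},
\begin{equation}\label{eq:padic}
p^{\nu_e(|\Sigma|)}\mid g(\Sigma)\qquad\text{for every $\Lambda'$-independent }\Sigma\subset\mathcal T'.
\end{equation}

Choose a maximal $\Lambda'$-independent $\Sigma\subset\mathcal T'$, possibly empty, subject to
\[
g_{\ell-e}(\Sigma)\ge P^{s'(\ell-e)|\Sigma|},
\]
and let $\Lambda''\subset\Lambda'$ be the subspace vanishing on $\Sigma$. A $\Lambda''$-independent set is disjoint from $\Sigma$, and its union with $\Sigma$ is $\Lambda'$-independent. So maximality and \eqref{eq:laplace} show that (b) holds for $\ell-e$, $\Lambda''$, and $\mathcal T'$.

The prime $p$ is counted in $g_\ell$ but not in $g_{\ell-e}$. If $\Sigma\ne\emptyset$, then \eqref{eq:padic} and the original hypothesis (b) therefore give $\nu_e(|\Sigma|)<s'e|\Sigma|$. By Lemma \ref{lem:loss} and the definition of $e_0$,
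\[
\mu(\Lambda'',Z)\ge\gamma_\ell-\frac{\gamma}{2L}\ge\gamma_{\ell-e}.
\]
This is trivially true if $\Sigma=\emptyset$ as well. By Lemma \ref{lem:monotone}, condition (a) holds for $\ell-e$ and $\Lambda''$ once a degenerate set is removed from $\mathcal T'$. We cover that set using the original $\Lambda'$ and $\ell$, and the rest by induction on $\ell$. In total we have used
\[
O\big(P^e(P^{\ell+Ne-N}+P^{\ell-e+Ne})\big)=O(P^{\ell+Ne})
\]
varieties, as claimed.
\end{proof}

\section{The dimension of spaces of symmetric forms}\label{sec:forms}

Give the $i$th of our $n$ points homogeneous coordinates $x_{i,0},\dots,x_{i,r}$. Let $I_{ij}$ be the ideal generated by the minors $x_{i,a}x_{j,b}-x_{i,b}x_{j,a}$. Define $\Lambda_{d,m}$ to be the space of rational polynomials that are symmetric in the $n$ points, homogeneous of degree $d$ in each, and contained in $I_{ij}^m$ for all $i<j$. Setting $x_{i,0}=1$, we also regard them as functions on $(\A^r)^n/S_n$.

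The next lemma is our only use of ramification. It is a variant of the inequalities between heights and discriminants in \cite{Silverman}, where the forms are determinants.

\begin{lemma}\label{lem:divisible}
Let $m$ be even, and let $F_1,\dots,F_R\in\Lambda_{d,m}$ have integer coefficients. If $x$ generates a field $K$ of degree $n$ and the $F_i(\x)$ are not all zero, then
\[
H(F_1(\x):\dots:F_R(\x))\ll H(x)^{nd}D_K^{-m/2},
\]
with an implied constant depending only on the $F_i$.
\end{lemma}

\begin{proof}
Take homogeneous coordinates $\alpha=(\alpha_0,\dots,\alpha_r)\in K^{r+1}$ for $x$, and let $\mathfrak c$ be the ideal they generate. Let $F$ be one of the $F_i$. Its value $F(\alpha)$ at the conjugates of $\alpha$ is rational, and $|F(\alpha)|\ll H(x)^{nd}(\Nm\mathfrak c)^d$. It thus suffices to show that
\[
F(\alpha)/(\Nm\mathfrak c)^d\in D_K^{m/2}\Z.
\]
Up to sign, the left side is unchanged by scaling $\alpha$. To check the assertion at a prime $p$, we may therefore assume that $\mathfrak c$ is prime to $p$.

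Let $\mathcal O$ be the ring of integers of the maximal unramified extension of $\Q_p$. Then $\mathcal O_K\otimes\mathcal O$ is a product of totally ramified rings $\mathcal O[\pi_j]$, with $\pi_j$ a uniformizer. It is generated over $\mathcal O$ by $\theta=(\pi_j+c_j)_j$, where the $c_j\in\mathcal O$ are distinct modulo $p$. Write $\alpha=G(\theta)$ with $G\in\mathcal O[t]^{r+1}$.

The polynomial $F(G(t_1),\dots,G(t_n))$ is divisible by each $(t_i-t_j)^m$ over the fraction field of $\mathcal O$. By Gauss's lemma it is divisible by their product over $\mathcal O$. Substituting the conjugates of $\theta$, we find that $F(\alpha)$ is divisible by $\operatorname{disc}(\theta)^{m/2}$, and $\operatorname{disc}(\theta)$ is a unit times $D_K$.
\end{proof}

We must now show that $\Lambda_{d,m}$ is large. The $\binom n2$ diagonals impose far more conditions than there are unknowns, but each involves only two of the points. The recursion below is a case of the quantum Lov\'asz local lemma of Ambainis, Kempe, and Sattath \cite{AKS}. In Lemmas \ref{lem:dimension} and \ref{lem:mass} we take
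\begin{equation}\label{eq:parameters}
r=\lceil\log_2n\rceil+3,\qquad d\text{ even},\qquad m=2\big\lfloor(1-2^{-1/2})d/2\big\rfloor,\qquad s=\frac d{2r}.
\end{equation}
In particular, $8n\le2^r<16n$.

\begin{lemma}\label{lem:dimension}
Assume \eqref{eq:parameters}. If $d$ is large in terms of $n$, then
\[
\dim\Lambda_{d,m}\ge\frac1{2^nn!}\binom{d-n+r}{r}^n.
\]
\end{lemma}

\begin{proof}
Let $V_a$ denote the forms of degree $a$ in $r+1$ variables. Put $d'=d-n$, $V=V_{d'}$, and $v=\dim V$. By Pieri's rule, $V\otimes V$ is the sum of the irreducible $\mathrm{GL}_{r+1}$-modules of highest weights $(2d'-j,j)$ for $0\le j\le d'$. The $j$th of these is generated by
\[
(x_{1,0}x_{2,0})^{d'-j}(x_{1,0}x_{2,1}-x_{1,1}x_{2,0})^j.
\]
The sum $V'$ of those with $j\ge m$ therefore lies in $I_{12}^m$. By Pieri's rule again, the other summands make up $V_{2d'-m+1}\otimes V_{m-1}$. Hence $V'$ has codimension
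\[
w=\binom{2d'-m+1+r}{r}\binom{m-1+r}{r}.
\]
As $d\to\infty$, we have $w/v^2\to(1+2^{-1/2})^r(1-2^{-1/2})^r=2^{-r}$. So $4nw\le v^2$ for large $d$.

Let $E_j\subset V^{\otimes j}$ consist of the tensors that lie in $V'\otimes V^{\otimes(j-2)}$ for every choice of two factors, with $E_0=\Q$ and $E_1=V$. For $j\ge2$, the space $E_j$ is the common kernel of $j-1$ maps on $E_{j-1}\otimes V$, the $i$th of which reduces the factors $i$ and $j$ modulo $V'$. The conditions on the other $j-2$ factors already hold, so each image lies in a copy of $E_{j-2}\otimes((V\otimes V)/V')$. Thus
\[
\dim E_j\ge v\dim E_{j-1}-(j-1)w\dim E_{j-2}.
\]
Since $2nw/v\le v/2$, induction gives $\dim E_j\ge(v/2)\dim E_{j-1}$ for $j\le n$. Hence $\dim E_n\ge(v/2)^n$.

It remains to symmetrize. The $n!$ monomials $\prod_ix_{i,1}^{a_i}$ with $0\le a_i<i$ are a basis of $\Q(x_{1,1},\dots,x_{n,1})$ over its symmetric subfield. Let $\beta_a$ be their homogenizations to degree $n$ in each point. The matrix $(\pi\beta_a)_{\pi\in S_n,\,a}$ is then nonsingular, so
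\[
F\mapsto\Big(\sum_{\pi\in S_n}\pi(\beta_aF)\Big)_a
\]
embeds $E_n$ in $\Lambda_{d,m}^{\oplus n!}$.
\end{proof}

To pass from dimensions to Taylor coefficients, we specialize to a grid. The following lemma is standard; its second part is a case of the Schwartz--Zippel lemma with multiplicities. It takes the place of the Alexander--Hirschowitz theorem used in \cite{Couveignes,LOT}.

\begin{lemma}\label{lem:grid}
Let $\Gamma=\{0,\dots,k-1\}^r$ and $j\ge1$.

1) The polynomials of degree at most $k(j+r)$ surject onto $\prod_{c\in\Gamma}\C[x_1,\dots,x_r]/\mathfrak m_c^j$.

2) A nonzero polynomial lying in $\mathfrak m_c^j$ for every $c\in\Gamma$ has degree at least $kj$.
\end{lemma}

\begin{proof}
The ideal $I$ of $\Gamma$ is generated by the polynomials $\phi_i=x_i(x_i-1)\cdots(x_i-k+1)$, and $I^j=\bigcap_c\mathfrak m_c^j$. The products $x^a\phi^b$ with $0\le a_i<k$ and $b_i\ge0$ have the distinct leading monomials $x^{a+kb}$, and form a basis of $\C[x]$. Those with $|b|\ge j$ span $I^j$. Both assertions follow.
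\end{proof}

\begin{lemma}\label{lem:mass}
Assume \eqref{eq:parameters}, and let $Y=(\A^r)^n/S_n$. If $d$ is large in terms of $n$, then $\mu(\Lambda_{d,m},Y)\ge(2^{17}\sqrt r)^{-n}$.
\end{lemma}

\begin{proof}
Put $N=rn$, $j=nd/2=sN$, and $\rho=\rho_j(\Lambda_{d,m},Y)$. Since $\chi$ is generically a local isomorphism onto $Y$, the number $\rho$ is also the maximal rank of the Taylor expansion through degree $j$ at a point of $(\A^r)^n$.

By Lemma \ref{lem:grid}, a polynomial of degree at most $d$ on $\A^r$ is determined by its expansions through degree $d/2$ at the points of $\Gamma=\{0,1\}^r$. Taking tensor powers, an element of $\Lambda_{d,m}$ is determined by its expansions through total degree $j$ at the points of $\Gamma^n$. By symmetry, one point from each $S_n$-orbit is enough. There are $\binom{n+2^r-1}{n}\le2^{17n}$ orbits, so $\rho\ge2^{-17n}\dim\Lambda_{d,m}$.

The ranks are nondecreasing in the order of the expansion, and $q^s\ge\exp(-1)$. Hence $\mu\ge(1-q)^Nq^j\rho\ge(s+1)^{-N}\exp(-N)\rho$. Lemma \ref{lem:dimension} now gives
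\[
\mu^{1/n}\ge\frac{(d-n)^r\exp(-r)}{2^{18}\,n\,r!\,(s+1)^r}.
\]
As $d\to\infty$, the right side tends to
\[
\frac{2^r}{2^{18}n}\cdot\frac{r^r\exp(-r)}{r!}\ge\frac1{2^{15}\cdot3\sqrt r},
\]
by Stirling's formula. This proves the lemma.
\end{proof}

\section{Algebraic points in a residue class}

Proposition \ref{prop:cover} leaves us with varieties of relatively small dimension. To count points on them, and to prove Theorem \ref{thm:explicit}, we apply the determinant method in $\A^r$ itself.

Throughout this section, $k^r\ge n$. For $j\ge1$, consider the map sending a polynomial of degree at most $k(j+r)$ to its Taylor coefficients of degree less than $j$ at $n$ variable points. By Lemma \ref{lem:grid}, its matrix has a maximal minor that is a nonzero integer polynomial on $(\A^r)^n$. Fix one for each $j$. Let $\Theta_b$ be the product of these minors for $j\le b$ and of all their $S_n$-translates.

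We call a prime $p$ \emph{$b$-regular} for a point $x$ of degree $n$ if $x$ is integral above $p$ and the rational number $\Theta_b(\x)$ is a $p$-adic unit. The factor with $j=1$ then shows that the conjugates of $x$ have distinct reductions, so $p$ is unramified in $\Q(x)$. If $\Theta_b(\x)\ne0$ and $H(x)\le T$, where $T\ge2$, then the primes that are not $b$-regular divide a nonzero integer of size $T^{O(1)}$. In particular, only $O(1)$ of them exceed any fixed positive power of $T$.

\begin{lemma}\label{lem:class}
Let $Z\subset\A^r$ be defined and irreducible over $\Q$, of dimension $e\ge1$ and degree at most $\Delta$, and let $\epsilon>0$. There are $b$ and $T_0$, depending only on $n,k,r,\Delta,\epsilon$, with the following property.

Let $T\ge T_0$, and let $Q\ge T^{k(1+1/e)+\epsilon}$ be squarefree. Let $\mathcal T\subset Z$ be a Galois-stable set of points of degree $n$ and height at most $T$. Suppose that every $p\mid Q$ is $b$-regular for every $x\in\mathcal T$, and that the $\chi(\x)$ are all congruent modulo $Q$. Then some rational polynomial of degree at most $b$ vanishes on $\mathcal T$ but not on $Z$.
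\end{lemma}

\begin{proof}
Let $h(j)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $j$. Reduced equidimensional varieties of bounded degree form a bounded family, so
\begin{equation}\label{eq:hilbert}
h(j)=\frac{\deg Z}{e!}j^e+O_{r,\Delta}(j^{e-1})\qquad(j\ge1).
\end{equation}
If the conclusion fails, there are $h=h(b)$ points of $\mathcal T$ and $h$ monomials of degree at most $b$ whose matrix of values $A$ is nonsingular.

Let $p\mid Q$, and let $w\mid p$ be a place of the Galois extension generated by $\mathcal T$. This place is unramified. Let $c_1,\dots,c_n$ be the conjugates of one point of $\mathcal T$. The congruence between the $\chi(\x)$ and unique factorization over $\overline{\mathbb F}_p$ show that each point of $\mathcal T$ is congruent to some $c_i$ modulo $p$ in the valuation ring of $w$.

Let $1\le j\le b/k-r$. By regularity, each monomial agrees to order $j$ at all the $c_i$ with a $w$-integral polynomial of degree at most $k(j+r)$. The two then have the same values on $\mathcal T$ modulo $p^j$. So $A$ is congruent modulo $p^j$ to a matrix of rank at most $h(k(j+r))$, and at least $h-h(k(j+r))$ of its elementary divisors are divisible by $p^j$. Thus $\det A$ is divisible at $w$ by $p^\nu$, where, by \eqref{eq:hilbert},
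\[
\nu=\sum_{1\le j\le b/k-r}\big(h-h(k(j+r))\big)=\Big(\frac{e}{k(e+1)}+O(1/b)\Big)bh.
\]
At every other place, we bound each entry in the row of $x$ by $\max(1,|x_1|,\dots,|x_r|)^b$. The product formula gives $Q^\nu\le h!\,T^{bh}$. This is a contradiction if first $b$ and then $T$ is large.
\end{proof}

\begin{lemma}\label{lem:count}
Let $0<\epsilon\le1$. There is a $b$, depending only on $n,k,r,\epsilon$, for which the following holds. Let $T$ be large, and let $\mathcal S$ be the set of points $x$ of degree $n$ with $H(x)\le T$ and $\Theta_b(\x)\ne0$.

1) If $p\ge T^{2k+1}$ is prime, there are $O(1)$ points $x\in\mathcal S$ for which $p$ is $b$-regular and $\chi(\x)$ lies in a given class modulo $p$.

2) We have $|\mathcal S|\ll T^{nk(r+1+\frac12+\dots+\frac1r)+nr\epsilon}$.
\end{lemma}

\begin{proof}
Start from $Z=\A^r$ and apply Lemma \ref{lem:class} for $e=r,r-1,\dots,1$, each time replacing $Z$ by the $\Q$-irreducible components of its intersection with the new hypersurface. The number and degrees of these components are bounded independently of $T$. Let $b$ be the largest of the $r$ values required by that lemma. Taking $Q=p$ at every stage proves the first assertion.

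For the second, put $P_r=T^{k(1+1/r)+\epsilon}$ and $P_e=T^{k/(e(e+1))}$ for $1\le e<r$, so that $P_r\cdots P_e=T^{k(1+1/e)+\epsilon}$. We may divide $\mathcal S$ into $O(1)$ Galois-stable sets, for each of which there are distinct primes $p_e\in(P_e,2P_e]$ that are $b$-regular for all its points. At the stage where $\dim Z=e$, subdivide further according to $\chi(\x)$ modulo $p_e$, and take $Q=p_r\cdots p_e$.

The variety $\chi(Z^n)$ has dimension $en$ and bounded degree, so by (V2) this step creates $O(P_e^{en})$ classes. Therefore $|\mathcal S|\ll\prod_{e=1}^rP_e^{en}$, which is the stated bound.
\end{proof}

\section{Bounds on the number of number fields}

Our last ingredient is a small generating point. The integral points used in \cite{LOT} have height $O(D_K^{1/n})$, and it is observed there that a factor of $2$ in the exponent is at stake. We recover this factor by allowing denominators. The family of ideal lattices below is also used by Bhargava and Vemulapalli \cite{BV} to construct small generators, and the final step of the proof follows \cite[Lemma 2.4]{EV}.

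\begin{lemma}\label{lem:small}
Let $\Theta$ be a nonzero polynomial on $(\A^r)^n$, and let $0<\epsilon<1/2$. Every field $K$ of degree $n$ is generated by a point $x\in K^r$ with $\Theta(\x)\ne0$ and $H(x)\ll_{n,r,\Theta,\epsilon}D_K^{1/(2n)+\epsilon}$.
\end{lemma}

\begin{proof}
Multiplying $\Theta$ by $\prod_{i<j}(x_{i,1}-x_{j,1})$, we may assume that its nonvanishing forces $x$ to generate $K$. We may also assume that $D_K$ is large.

Let $V$ be the space of real vectors $(v_\sigma)$, indexed by the embeddings of $K$ in $\C$, with $v_{\bar\sigma}=v_\sigma$ and $\sum v_\sigma=0$. For an ideal $\mathfrak a$ and $v\in V$, define
\[
\|\alpha\|=(\Nm\mathfrak a)^{-1/n}\max_\sigma\exp(v_\sigma)|\sigma(\alpha)|\qquad(\alpha\in\mathfrak a).
\]
Let $\mathfrak a$ run over representatives of the ideal classes, and $v$ over $V$ modulo the logarithms of the units. The space of pairs $(\mathfrak a,v)$ has volume $\asymp_nh_K\mathrm{Reg}_K$. By the Brauer--Siegel theorem in fixed degree \cite{Brauer}, this is $\gg_{n,\epsilon}D_K^{1/2-\epsilon/4}$.

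Put $A=D_K^{1/2-\epsilon}$, and suppose that some nonzero $\alpha\in\mathfrak a$ has $\|\alpha\|\le A^{1/n}$. Then $\alpha\mathfrak a^{-1}$ is an integral ideal of norm at most $A$. It determines $\mathfrak a$, and it determines $\alpha$ up to a unit. Given $\alpha$, the numbers $v_\sigma+\log|\sigma(\alpha)|-\frac1n\log\Nm\mathfrak a$ are at most $\frac1n\log A$ and have nonnegative sum, so $v$ is confined to a set of volume $O((\log A)^{n-1})$. There are $O(A(\log A)^{n-1})$ ideals of norm at most $A$. The pairs admitting such an $\alpha$ thus have volume $O(D_K^{1/2-\epsilon/2})$, and some pair admits none.

Fix such a pair. By Minkowski's second theorem, the successive minima of $\mathfrak a$ have product $\ll D_K^{1/2}$. All exceed $A^{1/n}$, so all are $\ll D_K^{1/(2n)+\epsilon}$. Let $\beta_1,\dots,\beta_n\in\mathfrak a$ be independent elements attaining them, and put
\[
\alpha_i=\sum_{j=1}^na_{ij}\beta_j\quad(0\le i\le r),\qquad x=(\alpha_1/\alpha_0,\dots,\alpha_r/\alpha_0).
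\]
Since $(\sigma(\beta_j))$ is invertible, $\Nm(\alpha_0)^{1+\deg\Theta}\Theta(\x)$ is a nonzero polynomial of bounded degree in the $a_{ij}$. It is therefore nonzero for some integers $a_{ij}=O(1)$. As the $\alpha_i$ lie in $\mathfrak a$, we have $H(x)\le\max_i\|\alpha_i\|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Take $b$ from Lemma \ref{lem:count}, and apply Lemma \ref{lem:small} to $\Theta_b$. For some $T\asymp X^{1/(2n)+\epsilon}$, every field with $D_K\le X$ is generated by a point counted in the second part of Lemma \ref{lem:count}. The theorem follows on renaming $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:explicit} and a suitable choice of $C$, we may assume that $n$ is large. It suffices to count fields with $X/2<D_K\le X$, for large $X$. Choose $r,d,m,s$ as in \eqref{eq:parameters}, with $d$ so large in terms of $n$ that Lemma \ref{lem:mass} applies, $s\ge1$, and $1-m/d\le2^{-1/2}+1/r$.

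Let $Y\subset\A^M$ be the image of $\chi$. Choose a basis $F_i=f_i\circ\chi$ of $\Lambda_{d,m}$, scaled so that the $F_i$ and the $f_i$ have integer coefficients. By Lemma \ref{lem:mass}, we may apply Proposition \ref{prop:cover} with
\[
N=rn,\qquad\gamma=(2^{17}\sqrt r)^{-n},\qquad\delta=\Big(\frac{\log r}{r}\Big)^{1/3}.
\]
We obtain an open set $U$, and we have $\kappa=(1+O(\delta))\,2r/d$ and $e_0=O(n\delta^{-2}\log r)$, with absolute implied constants.

Take $b$ from Lemma \ref{lem:count}, with $k=2$ and $\epsilon=1$. By Lemma \ref{lem:small}, each of our fields is generated by a point $x$ with
\[
\chi(\x)\in U,\qquad\Theta_b(\x)\ne0,\qquad H(x)\le T:=X^{(1+1/r)/(2n)}.
\]
By Lemma \ref{lem:divisible} and the bound $H(\chi(\x))\ll T^n$, the point $\chi(\x)$ satisfies both height conditions of Proposition \ref{prop:cover} for some
\[
B\asymp_nX^{((1+1/r)d-m)/2}.
\]
These points therefore lie on
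\[
O_n(B^\kappa)=O_n\big(X^{(1+O(\delta))(r/\sqrt2+2)}\big)
\]
varieties of dimension less than $e_0$ and degree $O_n(1)$.

Fix one of these varieties. Each $x$ has a $b$-regular prime $p$ among the first $O_n(1)$ primes in $(T^5,2T^5]$. For each such $p$, (V2) leaves $O_n(p^{e_0})$ possibilities for $\chi(\x)$ modulo $p$. By the first part of Lemma \ref{lem:count}, each possibility accounts for $O_n(1)$ fields. So the variety contributes $O_n(T^{5e_0})=O_n(X^{O(\delta^{-2}\log r)})$ fields. The total exponent is
\[
\frac r{\sqrt2}+O(\delta r+\delta^{-2}\log r)=\frac r{\sqrt2}+O\big(r^{2/3}(\log r)^{1/3}\big).
\]
Since $r=\log_2n+O(1)$, the theorem follows.
\end{proof}

\section{Scope for improvement}\label{sec:scope}

We close with three informal comments on what remains.

First, the natural next goal is an exponent independent of $n$, and the construction of Section \ref{sec:forms} appears unable to supply one. Suppose that $n=k^r+1$. As a function of one point, a nonzero element of $\Lambda_{d,m}$ vanishes to order $m$ at $k^r$ general points. Specializing these to a grid, Lemma \ref{lem:grid} gives $m/d\le1/k$. The exponent \eqref{eq:heuristic} is then at least $r(k-1)/2\ge\frac12\log(n-1)$.

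Second, there is room between $1/2$ and our constant. Proposition \ref{prop:cover} tolerates the loss of a factor $\exp(o(rn))$ in $\dim\Lambda_{d,m}$, so any increase in $m/d$ within that allowance would improve Theorem \ref{thm:main}. With $t=m/d$, the proof of Lemma \ref{lem:dimension} requires $n(1-(1-t)^2)^r\ll1$. This has the shape of the Gilbert--Varshamov bound for $n$ unit vectors in $\C^{r+1}$ whose inner products have absolute value at most $1-t$, which suggests that increasing $t$ may be difficult.

Finally, the secondary term in Theorem \ref{thm:main} makes that result useful only for very large $n$. It arises because Lemma \ref{lem:loss} is a concentration estimate. Precise information about the Taylor expansions of $\Lambda_{d,m}$ might allow ramification to be exploited in small degree, where Theorem \ref{thm:explicit} gives nothing new for $n\le27$.

\end{document}
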